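\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\bE{\mathbf{E}}\def\H{\mathbb{H}}
\def\Ac{\mathcal{A}}\def\Ec{\mathcal{E}}\def\Fc{\mathcal{F}}\def\Gc{\mathcal{G}}
\def\Hc{\mathcal{H}}\def\Kc{\mathcal{K}}\def\Lc{\mathcal{L}}\def\Pc{\mathcal{P}}
\def\Rc{\mathcal{R}}\def\Tc{\mathcal{T}}\def\Wc{\mathcal{W}}\def\Yc{\mathcal{Y}}
\def\d{\mathrm{d}}\def\eps{\varepsilon}
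\def\sA{\mathsf{A}}\def\sV{\mathsf{V}}\def\sfp{\mathsf{p}}
\def\sfg{\mathsf{g}}\def\sff{\mathsf{f}}\def\sfv{\mathsf{v}}
\DeclareMathOperator{\emp}{emp}\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{A Parisi formula for the optimal control of non exchangeable systems with disordered interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We identify the large population limit of a cooperative stochastic control problem in which $N$ heterogeneous diffusions interact through their empirical law and, in the cost, through independent random couplings of size $N^{-1/2}$. Such couplings do not average out, and graphon mean field theory does not describe them. Without any convexity or smallness assumption, we prove that the optimal cost per agent converges to a constant which does not depend on the law of the couplings. The limit is the value of a randomized control problem for one agent. Its criterion is the usual non exchangeable mean field cost minus a sum of zero temperature Parisi functionals, evaluated at the increments of the agent's forecast of its own trajectory. We apply the result to quadratic control costs.
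\end{abstract}

\noindent{\bf MSC Classification}: 49N80; 93E20; 60K35; 82B44.

\medskip
\noindent{\bf Key words}: non exchangeable systems; large population limit; disordered interactions; Parisi formula; non convex stochastic control.

\tableofcontents

\section{Introduction}

Mean field control replaces a cooperative problem for $N$ diffusions by a problem for a single one. For identical agents this replacement is justified in great generality \cite{Lacker}, and optimal rates are now known \cite{Munoz}. To describe heterogeneous populations, the model of \cite{DFKP} gives each agent a label $u\in I=[0,1]$ and lets the coefficients depend on the laws attached to all the labels. Kharroubi, Mekkaoui and Pham \cite{KMP} proved a maximum principle for this model, and solved the resulting forward-backward system for linear dynamics and convex costs. See \cite{CL} for graphon interactions, and \cite{Djete,MP} for the passage from $N$ agents to the limit.

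In all these works an agent only feels an average over the population. For a pairwise cost with weights $w_{ij}$, the quantitative form of this hypothesis is $\sum_{i,j}w_{ij}^2=o(N)$. Under it, Jackson and Lacker \cite{JL} showed for convex costs that decentralized controls are nearly optimal. The hypothesis fails for the simplest network whose links are heterogeneous one by one, namely $w_{ij}=N^{-1/2}G_{ij}$ with independent, centered $G_{ij}$ of variance one. This leads us to the dynamics
\begin{equation}\label{eq:dyn}
\d X^i_t=b(U^i,X^i_t,\mu^N_t,\alpha^i_t)\,\d t+\sigma(U^i,X^i_t,\mu^N_t)\,\d W^i_t,\qquad X^i_0=\xi^i,\qquad
\mu^N_t=\frac1N\sum_{j=1}^N\delta_{(U^j,X^j_t)},
\end{equation}
where $U^i$ is the label of agent $i$, and to the cost
\begin{equation}\label{eq:cost}
\begin{aligned}
J_N(\alpha)={}&\frac1N\sum_{i=1}^N\E\Big[\int_0^Tf(U^i,X^i_t,\mu^N_t,\alpha^i_t)\,\d t+g(U^i,X^i_T,\mu^N_T)\Big]\\
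&-\frac1N\sum_{i,j=1}^N\frac{G_{ij}}{\sqrt N}\,\E\Big[\int_{[0,T]}\phi(U^i,X^i_t)\cdot\phi(U^j,X^j_t)\,\kappa(\d t)\Big],
\end{aligned}
\end{equation}
where $\kappa$ is a finite measure. The planner knows $G$ and observes all the agents. Does $V_N=\inf_\alpha J_N(\alpha)$ converge, and which control problem describes its limit?

This question was raised by Urbani \cite{Urbani}, who studied a model of this type by non rigorous methods of statistical physics. Much is known about related problems. Uncontrolled dynamics with such couplings have a limit \cite{BG}. Static problems are solved by the Parisi formula \cite{Talagrand}, which extends to vector spins \cite{Panchenko,Chen} and to the path space free energies of quantum spin glasses \cite{AB,MW}. Stochastic control also appears as a tool for computing algorithmic thresholds of static problems \cite{EMS,HSS}. However, the value of \eqref{eq:cost} is in general neither a ground state energy nor a free energy, because optimizations and expectations alternate in time. We know of no earlier proof that it converges for general non convex data.

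\paragraph{Our work and contributions.}
We answer both questions for arbitrary Lipschitz coefficients. Consider one agent with McKean-Vlasov dynamics who, at each time $t_k$ of a grid, draws a private random variable $R_k$. Let $\Fc_k^-$ and $\Fc_k$ be its information just before and just after this draw. Let $S=(\phi(U,X_t))_{t\le T}$, and let $m_k=\E[S\mid\Fc_k]$ be its forecast of $S$, with $m_{-1}=0$. Theorem \ref{thm:main} states that
\begin{equation}\label{eq:intro}
\lim_{N\to\infty}V_N=\inf\Big\{\E\Big[\int_0^Tf(U,X_t,\mu_t,\alpha_t)\,\d t+g(U,X_T,\mu_T)\Big]-\sum_k\Ec\big(m_k-m_{k-1}\,\big|\,\Fc_k^-\big)\Big\},
\end{equation}
where $\mu_t$ is the law of $(U,X_t)$ and the infimum runs over grids and controls. Here $\Ec$ is a zero temperature Parisi functional, given by the explicit formula \eqref{eq:E}. The draw $R_k$ stands for the freedom that the planner has to distribute roles among agents with the same history, and $\Ec$ is the gain from doing so with knowledge of $G$. When $\phi=0$ we recover the problem of \cite{DFKP,KMP}, in the label-state form of \cite{LS}.

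The main point of \eqref{eq:intro} is that the gains at different times add up as if each time had its own independent matrix, although the same $G$ is used throughout and the past decisions depend on it in an intricate way. We prove this through estimates which hold simultaneously for all possible pasts.

The proof uses one deep result, the Parisi formula for vector spins, and adapts several known ideas. The use of orthogonality to obtain uniform concentration comes from the TAP theory of Subag \cite{Subag} and Chen, Panchenko and Subag \cite{CPS}. To create orthogonality we use the pinning lemma \cite{Montanari,RT} for one bound, and Chatterjee's argument for disorder chaos \cite{Chatterjee} for the other. We also use the interpolation of Guerra and Toninelli \cite{GT}, and the replacement method in the spirit of \cite{CH}.

\paragraph{Outline of the paper.}
Section 2 sets up the $N$-agent problem. Section 3 constructs the functional $\Ec$ and states the main theorem. Section 4, which is the core of the paper, proves it for models with finitely many times, actions and noise values. Section 5 passes to continuous time, and Section 6 treats quadratic control costs.

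\paragraph{Notations.}
\begin{itemize}
\item $|\cdot|$ is the Euclidean, Hilbert or Frobenius norm, $\|\cdot\|$ is the operator norm, $A:B=\tr(AB^\top)$, and $\preceq$ is the order on symmetric matrices.
\item $\bE$ is the expectation over $G$, and $\E$ is the expectation over all other randomness. We set $\|Z\|_2=(\E|Z|^2)^{1/2}$. The law of $Z$ is $\Lc(Z)$, and $\Ent(\cdot\,|\,\cdot)$ is the relative entropy. $\Pc_2(E)$ is the Wasserstein space, with distance $\Wc_2$.
\item For $z=(z^1,\dots,z^N)$ we set $\emp(z)=\frac1N\sum_i\delta_{z^i}$. Given $\tau=(\tau^1,\dots,\tau^N)$, we write $w\sim_\tau z$ if $w$ is obtained from $z$ by a permutation of the indices which leaves $\tau$ unchanged.
\item Constants $C$ may change from line to line. They never depend on $N$, on the realization of $G$, or on the control.
\item If $G$ is standard Gaussian and $F,F_1,\dots,F_M$ are $L$-Lipschitz functions of $G$, then
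\begin{equation}\label{eq:gauss}
\bE e^{t(F-\bE F)}\le e^{t^2L^2/2},\qquad \bE\max_j(F_j-\bE F_j)\le L\sqrt{2\log M}.
\end{equation}
In this case we also have $\bE\|G\|\le2\sqrt N$ and $\bE\|G\|^2\le CN$.
\end{itemize}

\section{Control of non exchangeable systems with disordered interactions}

\subsection{Heterogeneous population and couplings}

Let $U$ be uniform on $I$, let $\xi$ be a square integrable $\R^d$-valued random variable, and let $W$ be a $d'$-dimensional Brownian motion independent of $(U,\xi)$. The agents carry independent copies $(U^i,\xi^i,W^i)$ of $(U,\xi,W)$. The $N\times N$ matrix $G$ is independent of them.

\begin{Assumption}\label{ass:G}
The entries of $G$ are independent, with mean $0$ and variance $1$. Moreover $\max_{i,j}\bE|G_{ij}|^3=o(\sqrt N)$ and $\bE\|G\|\le C\sqrt N$.
\end{Assumption}

By \cite{Latala}, the last two conditions hold when the fourth moments are uniformly bounded. We set $c_N=1+N^{-1/2}\|G\|$.

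Fix a finite measure $\kappa$ on $[0,T]$ and let $\H=L^2(\kappa;\R^\ell)$. For $v\in\H^N$ we define
\[
\Lambda(v)=N^{-1/2}\big(v^i\cdot v^j\big)_{i,j\le N},\qquad H_N(v)=G:\Lambda(v).
\]
With $|v|^2=\sum_i|v^i|^2$, we have
\begin{equation}\label{eq:Hlip}
|H_N(v)-H_N(w)|\le\frac{\|G\|}{\sqrt N}\,(|v|+|w|)\,|v-w|,\qquad
\Lambda(v):\Lambda(w)=\frac1N\Big|\sum_iv^i\otimes w^i\Big|^2 .
\end{equation}

\subsection{The control problem}

The measure argument of the coefficients ranges over $\Pc_2(I\times\R^d)$.

\begin{Assumption}\label{ass:coef}
The action set $A$ is a nonempty compact subset of a Euclidean space. The functions $b$, $\sigma$ and $\phi$, with values in $\R^d$, $\R^{d\times d'}$ and $\R^\ell$, are Lipschitz. For every $R$, the real functions $f$ and $g$ are Lipschitz with constant $C(1+R)$ on the set where $|x|+\Wc_2(\mu,\delta_0)\le R$.
\end{Assumption}

For a fixed matrix $G$, a control is an $A^N$-valued process which is progressively measurable for the filtration generated by $(U^i,\xi^i,W^i)_{i\le N}$. Equation \eqref{eq:dyn} then has a unique solution, and standard estimates give
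\begin{equation}\label{eq:mom}
\E|X^i_t|^2\le C,\qquad \E|X^i_t-X^i_s|^2\le C|t-s| .
\end{equation}
Let $S^i=(\phi(U^i,X^i_t))_{t\le T}\in\H$, and let $C_N(\alpha)$ be the first line of \eqref{eq:cost}. Then
\[
J_N(\alpha)=C_N(\alpha)-\tfrac1N\E[H_N(S)],\qquad V_N=\inf_\alpha J_N(\alpha).
\]
The value $V_N$ is a function of $G$. By \eqref{eq:mom}, changing one entry of $G$ by $x$ changes $V_N$ by at most $CN^{-3/2}|x|$. The Efron-Stein inequality therefore gives
\begin{equation}\label{eq:var}
\bE|V_N-\bE V_N|^2\le C/N .
\end{equation}

\begin{Example}
Take $d=T=1$, $A=[-1,1]$, $b=a$, $\phi=x$, $\kappa=\delta_1$, and $\xi=\sigma=f=g=0$. Then $-V_N=\frac1N\max_{[-1,1]^N}H_N$. Up to the negligible diagonal terms, this is the ground state energy of the Sherrington-Kirkpatrick model. Thus the couplings have an effect of order one, and any general formula for $\lim V_N$ must contain Parisi's.
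\end{Example}

\section{The Parisi functional and the limit problem}

\subsection{A functional on collections of measures}

Let $\Tc$ be a finite set of types and $\Sigma$ a finite subset of $\H$, whose span we identify with $\R^D$. A \emph{Parisi parameter} $\pi$ consists of an integer $r\ge0$, numbers $0<\gamma_0<\dots<\gamma_r$, and $D\times D$ matrices $0=q_{-1}\preceq q_0\preceq\dots\preceq q_r$. Let $z_0,\dots,z_r$ be independent centered Gaussian vectors, $z_j$ having covariance $2(q_j-q_{j-1})$. For $\lambda:\Sigma\to\R$ we set
\[
\Phi_r=\frac1{\gamma_r}\log\sum_{v\in\Sigma}e^{\gamma_r(\lambda(v)+v\cdot(z_0+\dots+z_r))},\qquad
\Phi_j=\frac1{\gamma_j}\log\E_{z_{j+1}}e^{\gamma_j\Phi_{j+1}},\qquad \Phi(\pi,\lambda)=\E\Phi_0 .
\]
Let $\nu(\tau,v)=p_\tau\mu^\tau(v)$ be a probability on $\Tc\times\Sigma$ with rational masses, and let $Q(\nu)=\int v\otimes v\,\d\nu$. We define
\begin{equation}\label{eq:E}
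\Ec(\nu)=\inf_\pi\Big\{\sum_\tau p_\tau\inf_\lambda\Big[\Phi(\pi,\lambda)-\int\lambda\,\d\mu^\tau\Big]+\frac{\gamma_r}2|Q(\nu)-q_r|^2-\frac12\sum_{j<r}\gamma_j\big(|q_{j+1}|^2-|q_j|^2\big)\Big\}.
\end{equation}

\begin{Proposition}\label{prop:E}
(i) There is a unique continuous function on $\Pc_2(\Pc_2(\H))$, still denoted by $\Ec$, whose value at $\sum_\tau p_\tau\delta_{\mu^\tau}$ is \eqref{eq:E} for all such $\Tc,\Sigma,\nu$. For a square integrable $\H$-valued random variable $v$ and a $\sigma$-field $\Gc$, let $\Ec(v\,|\,\Gc)$ be its value at the law of $\Lc(v\,|\,\Gc)$. Then $\Ec(v\,|\,\Gc)\ge0$, with equality if $v$ is $\Gc$-measurable, and
\begin{equation}\label{eq:Elip}
|\Ec(v\,|\,\Gc)-\Ec(v'\,|\,\Gc)|\le2(\|v\|_2+\|v'\|_2)\,\|v-v'\|_2 .
\end{equation}
(ii) For any probability $\nu$ on $\Tc\times\Sigma$, write $\Ec(\nu)=\Ec(v\,|\,\tau)$ where $(\tau,v)$ has law $\nu$. This is a continuous function of $\nu$. If $G$ is Gaussian, then
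\[
\max_{\tau\in\Tc^N,\ v\in\Sigma^N}\Big|\frac1N\,\bE\max_{w\sim_\tau v}H_N(w)-\Ec(\emp(\tau,v))\Big|\longrightarrow0 .
\]
\end{Proposition}

We deduce this from the Parisi formula for vector spins. It is due to Panchenko \cite{Panchenko}, and we use it in the form of H.-B. Chen \cite[Theorem 1.1]{Chen}, written here for quadratic covariances and step paths.

\begin{Theorem}[\cite{Chen}]\label{thm:parisi}
Let $P$ be a nonzero finite measure with compact support in $\R^{D'}$. Let $\zeta$ be a nonnegative quadratic form on $D'\times D'$ matrices, invariant under transposition, such that $\nabla\zeta(q)\succeq0$ for $q\succeq0$. Let $\mathsf H_M$ be a centered Gaussian field on $(\R^{D'})^M$ with covariance $M\zeta(\frac1M\sum_lx^l\otimes\tilde x^l)$. Then
\[
\lim_{M\to\infty}\frac1M\bE\log\int e^{\mathsf H_M(x)-\frac12\Var\mathsf H_M(x)}P^{\otimes M}(\d x)
=\inf\Big\{\E Z_0+\frac12\zeta(q_r)-\frac12\sum_{j<r}x_j\big(\zeta(q_{j+1})-\zeta(q_j)\big)\Big\}.
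\]
The infimum is over $r\ge0$, $0<x_0<\dots<x_{r-1}<1$ and $0=q_{-1}\preceq q_0\preceq\dots\preceq q_r$. Here
\[
Z_r=\log\int e^{y\cdot(z_0+\dots+z_r)-\frac12y\cdot\nabla\zeta(q_r)y}P(\d y),\qquad Z_j=\frac1{x_j}\log\E_{z_{j+1}}e^{x_jZ_{j+1}},
\]
for independent centered Gaussian vectors $z_j$ with covariances $\nabla\zeta(q_j-q_{j-1})$.
\end{Theorem}

\begin{proof}[Proof of Proposition \ref{prop:E}]
Let $G$ be Gaussian. We proceed in three steps.

\medskip\noindent\textit{Step 1: existence of the limit.} Fix $\beta>0$. For $\nu=\emp(\tau,v)$ we set
\[
\sfg_N(\nu)=\frac1N\bE\max_{w\sim_\tau v}H_N(w),\qquad
\sff_N(\nu)=\frac1{\beta N}\bE\log\sum_{w\sim_\tau v}e^{\beta H_N(w)}-\frac\beta2|Q(\nu)|^2,
\]
the sum being over distinct $w$. These numbers depend only on $N$ and $\nu$, and
\begin{equation}\label{eq:sandwich}
0\le\sff_N(\nu)+\frac\beta2|Q(\nu)|^2-\sfg_N(\nu)\le\frac{\log|\Sigma|}\beta .
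\end{equation}
Concatenate two configurations of sizes $N_1,N_2$ and laws $\nu_1,\nu_2$ into one of size $N$ and law $\nu$. On the product of their sets of rearrangements, interpolate as in \cite{GT} between $H_N$ and the sum of two independent fields $H_{N_1},H_{N_2}$. For matrices $R_1,R_2$ put
\[
\mathsf d(R_1,R_2)=N_1|R_1|^2+N_2|R_2|^2-N\Big|\frac{N_1R_1+N_2R_2}N\Big|^2\ge0 .
\]
By \eqref{eq:Hlip} and Gaussian integration by parts, the derivative of the expected log-partition function is $\frac{\beta^2}2\big(\bE\langle\mathsf d(R_1,R_2)\rangle-\mathsf d(Q(\nu_1),Q(\nu_2))\big)$. Here $R_1,R_2$ are the overlap matrices of two replicas on the two blocks. Dropping the first term gives
\[
N\sff_N(\nu)\ge N_1\sff_{N_1}(\nu_1)+N_2\sff_{N_2}(\nu_2).
\]
Hence, for rational $\nu$ and along the $N$ for which $N\nu$ is integer valued, $\sff_N(\nu)$ converges to $\sff(\nu)=\sup_N\sff_N(\nu)$. Moreover $\sff$ is concave for rational convex combinations. Since $\beta$ is arbitrary, \eqref{eq:sandwich} shows that $\sfg_N(\nu)$ has a limit $\sfg(\nu)$.

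If two configurations $(\tau,v)$ and $(\tau',v')$ differ at $j$ sites, every rearrangement of one differs from some rearrangement of the other at no more than $2j$ sites. Adding sites with a new type and spin $0$ only changes the normalization of $\sfg_N$. Hence, by \eqref{eq:Hlip}, for $N'\le N$,
\[
|\sfg_N(\nu)-\sfg_{N'}(\nu')|\le C\big(|\nu-\nu'|+(N-N')/N\big)^{1/2}.
\]
Thus $\sfg$ extends continuously to all probabilities on $\Tc\times\Sigma$, and $\sfg_N\to\sfg$ uniformly.

\medskip\noindent\textit{Step 2: identification.} Fix rational $\nu$ with type marginal $p$, and functions $\lambda^\tau:\Sigma\to\R$. Choose $\tau_1,\dots,\tau_B$ with empirical law $p$. Take $N=BM$ sites, split into $M$ groups which each have types $\tau_1,\dots,\tau_B$. Consider
\[
\mathsf P(\lambda)=\lim_{M\to\infty}\frac1{\beta N}\bE\log\sum_{v\in\Sigma^N}\exp\beta\Big(H_N(v)+\sum_i\lambda^{\tau^i}(v^i)-\frac\beta2N|Q(\emp(\tau,v))|^2\Big).
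\]
We view each group as one spin in $\R^{BD}$ and apply Theorem \ref{thm:parisi}. The reference measure is $P=\bigotimes_{b}\sum_ve^{\beta\lambda^{\tau_b}(v)}\delta_v$. For a matrix $\mathsf q$ with diagonal blocks $\mathsf q^{bb}$, the covariance function is $\zeta(\mathsf q)=\beta^2B|q|^2$, where $q=\frac1B\sum_b\mathsf q^{bb}$. The gradient $\nabla\zeta(\mathsf q)$ is block diagonal with blocks $2\beta^2q$, so the recursion splits into $B$ independent ones. With $\gamma_j=\beta x_j$ and $q_r[v]=v\cdot q_rv$, we get
\begin{equation}\label{eq:P1}
\mathsf P(\lambda)=\inf_{\pi:\,\gamma_r=\beta}\Big\{\sum_\tau p_\tau\Phi\big(\pi,\lambda^\tau-\beta q_r[\cdot]\big)+\frac\beta2|q_r|^2-\frac12\sum_{j<r}\gamma_j\big(|q_{j+1}|^2-|q_j|^2\big)\Big\}.
\end{equation}
On the other hand, split the sum over $v$ according to $\emp(\tau,v)$, which takes polynomially many values. By \eqref{eq:gauss} and Step 1,
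\[
\mathsf P(\lambda)=\sup_{\nu'}\Big\{\sff(\nu')+\int\lambda\,\d\nu'\Big\},
\]
where $\nu'$ is rational with type marginal $p$. By concave duality, $\inf_\lambda\{\mathsf P(\lambda)-\int\lambda\,\d\nu\}$ is the upper semicontinuous envelope of $\sff$ at $\nu$. By \eqref{eq:sandwich} and the continuity of $\sfg$,
\[
\sfg(\nu)\le\inf_\lambda\Big\{\mathsf P(\lambda)-\int\lambda\,\d\nu\Big\}+\frac\beta2|Q(\nu)|^2\le\sfg(\nu)+\frac{\log|\Sigma|}\beta .
\]
Insert \eqref{eq:P1} and replace $\lambda^\tau$ by $\lambda^\tau+\beta q_r[\cdot]$. The middle term becomes the infimum \eqref{eq:E} restricted to $\gamma_r=\beta$. Taking the infimum over $\beta$ gives $\Ec(\nu)=\sfg(\nu)$.

\medskip\noindent\textit{Step 3: extension.} The number $\sfg(\nu)$ does not depend on the ambient set $\Sigma$. By \eqref{eq:E}, it does not change when two types with the same $\mu^\tau$ are merged. It is therefore a function of $\mathfrak m=\sum_\tau p_\tau\delta_{\mu^\tau}$.

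Take two such rational elements $\mathfrak m,\mathfrak m'$. Optimal couplings of rational measures can be chosen rational. So there is a triple $(\tau,v,v')$ with rational law such that $\Lc(v\,|\,\tau)$ has law $\mathfrak m$, $\Lc(v'\,|\,\tau)$ has law $\mathfrak m'$, and $\|v-v'\|_2=\Wc_2(\mathfrak m,\mathfrak m')$. Take configurations with this empirical law and apply the same permutations to $v$ and $v'$. Then \eqref{eq:Hlip} gives
\[
|\Ec(\mathfrak m)-\Ec(\mathfrak m')|\le2(\|v\|_2+\|v'\|_2)\,\Wc_2(\mathfrak m,\mathfrak m').
\]
Rational elements are dense, so $\Ec$ extends and satisfies \eqref{eq:Elip}. We have $\sfg_N\ge0$, with equality when $v^i$ is a function of $\tau^i$. This proves (i). Finally $\nu\mapsto\sum_\tau p_\tau\delta_{\mu^\tau}$ is continuous, so $\Ec(\nu)=\sfg(\nu)$ for all $\nu$. This proves (ii).
\end{proof}

\subsection{The limit control problem}

Let $R_0,R_1,\dots$ be independent uniform random variables, independent of $(U,\xi,W)$. For $n\ge1$ and $0\le k\le n$ we set $t_k=kT/n$ and
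\[
\Fc_k^-=\sigma(U,\xi,W_{\cdot\wedge t_k},R_0,\dots,R_{k-1}),\qquad \Fc_k=\Fc_k^-\vee\sigma(R_k).
\]
For an $\Fc_n$-measurable, square integrable $\H$-valued variable $S$, we define
\begin{equation}\label{eq:R}
\Rc_n(S)=\sum_{k=0}^n\Ec\big(m_k-m_{k-1}\,\big|\,\Fc_k^-\big),\qquad m_k=\E[S\,|\,\Fc_k],\quad m_{-1}=0 .
\end{equation}
The increments are orthogonal. Hence \eqref{eq:Elip} and the Cauchy-Schwarz inequality give a bound which is uniform in $n$:
\begin{equation}\label{eq:Rlip}
|\Rc_n(S)-\Rc_n(S')|\le2(\|S\|_2+\|S'\|_2)\,\|S-S'\|_2 .
\end{equation}

\begin{Definition}
We denote by $\Ac_n$ the set of $A$-valued processes $\alpha$ whose restriction to $[t_k,t_{k+1})$ is $\mathcal B([t_k,t_{k+1}))\otimes\Fc_k$-measurable for each $k$. For $\alpha\in\Ac_n$, let $X$ solve
\[
\d X_t=b(U,X_t,\mu_t,\alpha_t)\,\d t+\sigma(U,X_t,\mu_t)\,\d W_t,\qquad X_0=\xi,\qquad \mu_t=\Lc(U,X_t).
\]
Let $S=(\phi(U,X_t))_{t\le T}$ and $C(\alpha)=\E[\int_0^Tf(U,X_t,\mu_t,\alpha_t)\d t+g(U,X_T,\mu_T)]$. We set
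\begin{equation}\label{eq:V}
J^{(n)}(\alpha)=C(\alpha)-\Rc_n(S),\qquad V^{(n)}=\inf_{\alpha\in\Ac_n}J^{(n)}(\alpha),\qquad V=\inf_{n\ge1}V^{(n)} .
\end{equation}
\end{Definition}

We can now state the main result.

\begin{Theorem}\label{thm:main}
Under Assumptions \ref{ass:G} and \ref{ass:coef}, we have
\[
\lim_{N\to\infty}\bE|V_N-V|^2=0 .
\]
Moreover $0\le V^{(n)}-V\le Cn^{-1/2}$.
\end{Theorem}

\begin{Remark}
The argument of $\Ec$ is the law of a collection of measures, that is, of an element of the space $L^2(\Pc_2(\H))$ used in \cite{DFKP,KMP}. In the $k$-th term of \eqref{eq:R}, the role of the label is played by the whole history of the agent. A control which does not use the $R_k$ has $\Rc_n(S)=0$. Thus $V$ is the value of the mean field problem, corrected by a reward for randomizing.
\end{Remark}

\begin{Remark}
The horizon and the strength of the couplings are arbitrary, and $\sigma$ may be degenerate. The theorem does not cover a controlled volatility, random couplings in the drift, or pair interactions which are not of the form $\phi\cdot\phi$. It gives no rate in $N$, and the nearly optimal controls built in the proof are not claimed to be efficiently computable.
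\end{Remark}

\section{Convergence for finite models}

A \emph{finite model} consists of the following data:
\begin{itemize}
\item finite sets $E_0,\dots,E_n$ with probabilities $\sfp_0,\dots,\sfp_n$, and a finite action set $\sA$;
\item a continuous function $\Psi$ on the simplex $\Pc(\Yc)$, where $\Yc=\prod_{k=0}^n(E_k\times\sA)$ is the set of histories;
\item a continuous map $s:\Yc\times\Pc(\Yc)\to\R^D\subset\H$. We let $K$ be a bound for $|s|$.
\end{itemize}
A \emph{policy} for $N$ agents is a sequence $(e_k,a_k)\in E_k^N\times\sA^N$ adapted to some filtration $(\Gc_k)_{0\le k\le n}$, such that $e_k$ has law $\sfp_k^{\otimes N}$ and is independent of $\Gc_{k-1}$. Here $\Gc_{-1}$ is trivial. With $y^i=(e^i_k,a^i_k)_{k\le n}$, we set
\[
\hat\nu=\emp(y),\qquad S^i=s(y^i,\hat\nu),\qquad \sV_N=\inf\E\big[\Psi(\hat\nu)-\tfrac1NH_N(S)\big],
\]
the infimum being over policies, for fixed $G$. The value $\sV_N$ is given by the backward recursion which alternates a minimum over $a_k$ and an expectation over $e_k$. In particular it is attained by a policy for which $\Gc_k=\sigma(e_0,\dots,e_k)$.

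A \emph{strategy} for one agent consists of independent finitely valued variables $e_0,r_0,\dots,e_n,r_n$, with $e_k\sim\sfp_k$, and of actions $a_k\in\sA$ which are functions of $(e_j,r_j)_{j\le k}$. Let $\nu$ be the law of its history $y$. Its cost is $\Psi(\nu)-\Rc_n(s(y,\nu))$, where \eqref{eq:R} is computed with
\[
\Fc_k^-=\sigma(e_0,r_0,\dots,e_{k-1},r_{k-1},e_k),\qquad \Fc_k=\Fc_k^-\vee\sigma(r_k).
\]
We denote by $\sV$ the infimum of this cost over all strategies.

\begin{Theorem}\label{thm:finite}
Under Assumption \ref{ass:G}, $\bE\sV_N\to\sV$ for every finite model.
\end{Theorem}

The matrix $G$ is Gaussian in Sections \ref{sec:lower} and \ref{sec:upper}. The general case follows in Section \ref{sec:univ}.

\subsection{A lower bound}\label{sec:lower}

The first lemma bounds the gain of one step, simultaneously for all pasts $\tau$.

\begin{Lemma}\label{lem:A}
Let $\Tc$ and $E$ be finite sets, $\sfp$ a probability on $E$, and $\eta,\delta\in(0,1)$. Let $\Sigma\ni0$ be a finite subset of the ball of radius $2K$ in $\R^D$. For $\tau\in\Tc^N$ define
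\[
\Xi(\tau)=\sup\E\Big[\frac1NH_N(v)-\Ec\big(\emp((\tau,e),\bar v)\big)\Big],
\]
where the supremum is over all laws of $(e,v,\bar v)\in E^N\times(\R^D)^N\times\Sigma^N$ such that
\begin{equation}\label{eq:constr}
\max_i|v^i-\bar v^i|\le\eta,\qquad \Ent\big(\Lc(e)\,\big|\,\sfp^{\otimes N}\big)\le\delta N,\qquad |\E\Lambda(v)|\le\delta\sqrt N .
\end{equation}
Then $\Xi\ge0$ and
\[
\limsup_N\bE\max_\tau\Xi(\tau)\le C_K(\eta+\sqrt\delta)+\delta\sqrt{2\log|\Tc|},
\]
where $C_K$ depends only on $K$. If $|\Tc|=1$, the third constraint can be dropped.
\end{Lemma}

\begin{proof}
Taking $v=\bar v=0$ gives $\Xi\ge0$. By the third constraint, $\Xi(\tau)$ is a supremum of affine functions of $G$ with slopes at most $\delta N^{-1/2}$. Since there are $|\Tc|^N$ values of $\tau$, \eqref{eq:gauss} gives
\[
\bE\max_\tau\Xi(\tau)\le\max_\tau\bE\Xi(\tau)+\delta\sqrt{2\log|\Tc|}.
\]
This is the only use of that constraint. Now fix $\tau$, and for $e\in E^N$ let
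\[
\Delta(e)=\max_{\bar v\in\Sigma^N}\Big\{\frac1NH_N(\bar v)-\Ec\big(\emp((\tau,e),\bar v)\big)\Big\}.
\]
This is a $4K^2N^{-1/2}$-Lipschitz function of $G$. Group the $\bar v$ according to the polynomially many empirical laws. Proposition \ref{prop:E}(ii) and \eqref{eq:gauss} then give $\bE\Delta(e)\le\eps_N$, where $\eps_N\to0$ does not depend on $(\tau,e)$. By \eqref{eq:Hlip} and the entropy inequality, for $t>0$,
\[
\Xi(\tau)\le C_K\eta\,c_N+\frac\delta t+\frac1{tN}\log\sum_e\sfp^{\otimes N}(e)\,e^{tN\Delta(e)} .
\]
By Jensen's inequality and \eqref{eq:gauss}, the expectation of the last term is at most $\eps_N+8K^4t$. We conclude by taking $t=\sqrt\delta$.
\end{proof}

\begin{Proposition}\label{prop:lower}
We have $\liminf_N\bE\sV_N\ge\sV$.
\end{Proposition}

\begin{proof}
Fix $\eta,\delta\in(0,1)$, a matrix $G$, and an optimal policy with $\Gc_k=\sigma(e_0,\dots,e_k)$.

\medskip\noindent\textit{Step 1: revealing a few agents.} For a $\sigma$-field $\Gc$, let $\mathsf c(\Gc)=N^{-2}\sum_{i,l}|\Cov(S^i,S^l\,|\,\Gc)|^2$. If $\hat\nu$ is $\Gc$-measurable, then $S^l$ is measurable for $\Gc\vee\sigma(y^l)$. Hence
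\[
\Cov(S^i,S^l\,|\,\Gc)=\E\big[(\E[S^i\,|\,\Gc,y^l]-\E[S^i\,|\,\Gc])\otimes S^l\,\big|\,\Gc\big],
\]
and therefore
\[
\E|\Cov(S^i,S^l\,|\,\Gc)|^2\le K^2\big(\|\E[S^i\,|\,\Gc,y^l]\|_2^2-\|\E[S^i\,|\,\Gc]\|_2^2\big).
\]
Pick indices $l_1,l_2,\dots$ independently and uniformly. Apply this bound to $\Gc=\Gc_k\vee\sigma(\hat\nu,y^{l_1},\dots,y^{l_j})$ and $l=l_{j+1}$, and average over $i$ and the indices. The sum over $0\le j\le\sqrt N$ telescopes and is at most $K^4$. Summing also over $k$, we find deterministic $j\le\sqrt N$ and $l_1,\dots,l_j$ such that
\begin{equation}\label{eq:pin}
\sum_{k=0}^n\E\,\mathsf c(\Hc_k)\le CN^{-1/2},\qquad\text{where }\Hc_k=\Gc_k\vee\sigma(\Theta),\quad\Theta=(\hat\nu,y^{l_1},\dots,y^{l_j}).
\end{equation}
The variable $\Theta$ takes at most $e^{C\sqrt N}$ values. Since $e_k$ is independent of $\Gc_{k-1}$, we have for $k\ge0$
\begin{equation}\label{eq:ent}
\E\,\Ent\big(\Lc(e_k\,|\,\Hc_{k-1})\,\big|\,\sfp_k^{\otimes N}\big)\le C\sqrt N ,
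\end{equation}
because the left side is the mutual information of $e_k$ and $\Theta$ given $\Gc_{k-1}$.

Let $m_k=\E[S\,|\,\Hc_k]$ for $k\ge0$, $m_{-1}=0$, and $v_k=m_k-m_{k-1}$. Since $H_N$ is a quadratic form and $m_n=S$,
\begin{equation}\label{eq:orth}
\E H_N(S)=\sum_{k=0}^n\E H_N(v_k).
\end{equation}
For $k\ge1$, the positive semidefinite matrices $\E[\Lambda(v_{k'})\,|\,\Hc_{k-1}]$, $k'\ge k$, add up to the matrix with entries $N^{-1/2}\tr\Cov(S^i,S^l\,|\,\Hc_{k-1})$. The Frobenius norm is monotone on positive semidefinite matrices, so \eqref{eq:pin} gives
\begin{equation}\label{eq:small}
\E\big|\E[\Lambda(v_k)\,|\,\Hc_{k-1}]\big|^2\le DN\,\E\,\mathsf c(\Hc_{k-1})\le C\sqrt N,\qquad k\ge1 .
\end{equation}

\medskip\noindent\textit{Step 2: bounding each increment.} Fix a finite $\eta/2$-net of the ball of radius $K$. Let $\bar m^i_k$ be a nearest point to $m^i_k$ in this net, with $\bar m_{-1}=0$, and let $\bar v_k=\bar m_k-\bar m_{k-1}$. Define the extended histories
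\[
\tau^i_k=(e^i_j,a^i_j,\bar m^i_j)_{j<k},\qquad 0\le k\le n+1,\qquad \hat\rho=\emp(\tau_{n+1}).
\]
The vector $\tau_k$ is $\Hc_{k-1}$-measurable, and its coordinates lie in a finite set $\Tc_k$ which does not depend on $N$ or $\delta$. For a probability $\rho$ on $\Tc_{n+1}$, we denote the coordinates on $\Tc_{n+1}$ by the same letters. We let $\nu_\rho$ be the law of $y$ under $\rho$, and set
\[
\bar\Rc(\rho)=\sum_{k=0}^n\Ec\big(\bar m_k-\bar m_{k-1}\,\big|\,\tau_k,e_k\big),
\]
computed under $\rho$. This function is continuous by Proposition \ref{prop:E}(ii).

By \eqref{eq:ent}, \eqref{eq:small} and Markov's inequality, the conditional law of $(e_k,v_k,\bar v_k)$ given $\Hc_{k-1}$ satisfies \eqref{eq:constr} outside an event of probability $C_\delta N^{-1/2}$. For $k=0$ the third constraint is not needed, since $|\Tc_0|=1$. On the exceptional event we use $|H_N(v_k)|\le CNc_N$. Let $\Xi_k$ be the function of Lemma \ref{lem:A} for step $k$. Then \eqref{eq:orth} gives
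\begin{equation}\label{eq:step2}
\sV_N\ge\E\big[\Psi(\nu_{\hat\rho})-\bar\Rc(\hat\rho)\big]-\sum_{k=0}^n\max_\tau\Xi_k(\tau)-C_\delta c_NN^{-1/2}.
\end{equation}

\medskip\noindent\textit{Step 3: $\hat\rho$ is close to the law of a strategy.} Fix $\tau\in\Tc_k$ and $x\in E_k$, and condition on $\Hc_{k-1}$. The entropy inequality, Hoeffding's inequality and \eqref{eq:ent} give
\[
\E\Big|\frac1N\sum_i\mathbf 1_{\{\tau^i_k=\tau\}}\big(\mathbf 1_{\{e^i_k=x\}}-\sfp_k(x)\big)\Big|\le CN^{-1/4}.
\]
For $k\ge1$, \eqref{eq:small} gives
\[
\E\Big|\frac1N\sum_i\mathbf 1_{\{\tau^i_k=\tau\}}v^i_k\Big|^2\le N^{-1/2}\,\E\big|\E[\Lambda(v_k)\,|\,\Hc_{k-1}]\big|\le CN^{-1/4}.
\]
Let $\Kc$ be the set of probabilities $\rho$ on $\Tc_{n+1}$ under which
\begin{itemize}
\item[(a)] $e_k$ has law $\sfp_k$ and is independent of $\tau_k$, for all $k$;
\item[(b)] $|\E[\bar m_k-\bar m_{k-1}\,|\,\tau_k]|\le\eta$ for $k\ge1$;
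\item[(c)] $|\bar m_n-s(y,\nu_\rho)|\le\eta$.
\end{itemize}
Written in integrated form, these conditions say that finitely many continuous nonnegative functions of $\rho$ vanish. The measure $\hat\rho$ satisfies (c). By the two estimates above, the other functions tend to $0$ in probability at $\hat\rho$, uniformly in $G$. By compactness of the simplex, uniformly in $G$,
\begin{equation}\label{eq:step3}
\E\big[\Psi(\nu_{\hat\rho})-\bar\Rc(\hat\rho)\big]\ge\min_{\rho\in\Kc}\big\{\Psi(\nu_\rho)-\bar\Rc(\rho)\big\}-o(1).
\end{equation}

By (a), each $\rho\in\Kc$ is generated by a strategy: let $r_k$ list, for each possible value of $(\tau_k,e_k)$, one draw of $(a_k,\bar m_k)$ from its conditional law. For a function of the extended history, conditioning on $\Fc_k$ then amounts to conditioning on $\tau_{k+1}$, and conditioning on $\Fc_k^-$ amounts to conditioning on $(\tau_k,e_k)$. By (b) and (c), $\E[s(y,\nu_\rho)\,|\,\Fc_k]$ is within $(n+1)\eta$ of $\bar m_k$. So by \eqref{eq:Elip}, the minimum in \eqref{eq:step3} is at least $\sV-C\eta$, where $C$ depends only on $n$ and $K$.

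We insert this in \eqref{eq:step2}, take the expectation over $G$, and apply Lemma \ref{lem:A}. The result follows by letting $N\to\infty$, then $\delta\to0$, then $\eta\to0$.
\end{proof}

\subsection{An upper bound}\label{sec:upper}

We now show that the gain $\Ec$ can be collected at each step, again simultaneously for all pasts.

Let $e,r$ be independent finitely valued variables and $\Tc$ a finite set. Let $\sfv(\tau,e,r)\in\R^D$ satisfy $\E\,\sfv(\tau,e,r)=0$ for each $\tau\in\Tc$. Given $\tau\in\Tc^N$, draw $N$ independent copies $(e^i,r^i)$ of $(e,r)$. A \emph{rule} is a probability kernel which, given these draws, selects a vector $\tilde r\sim_{(\tau,e)}(r^1,\dots,r^N)$. It produces the vector $v^i=\sfv(\tau^i,e^i,\tilde r^i)$. For $\delta>0$ we set
\[
\Xi'(\tau)=\max\Big\{\frac1N\E H_N(v):\ \text{rules with }|\E\Lambda(v)|\le\delta\sqrt N\Big\}.
\]
For large $N$ the rule $\tilde r=r$ is allowed, since it has $|\E\Lambda(v)|\le C$. We also set $\bar\Ec(\tau)=\Ec(\sfv(\iota,e,r)\,|\,\iota,e)$, where $\iota$ has law $\emp(\tau)$ and is independent of $(e,r)$.

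\begin{Lemma}\label{lem:B}
We have $\limsup_N\bE\max_\tau\big(\bar\Ec(\tau)-\Xi'(\tau)\big)\le\delta\sqrt{2\log|\Tc|}$.
\end{Lemma}

\begin{proof}
The function $\Xi'(\tau)$ is $\delta N^{-1/2}$-Lipschitz in $G$. By \eqref{eq:gauss}, it suffices to show that $\bE\Xi'(\tau)\ge\bar\Ec(\tau)-o(1)$ uniformly in $\tau$. Fix $\tau$ and $\beta>0$, and let
\[
F(G)=\frac1\beta\,\E\log\sum_{\tilde r}e^{\beta H_N(v)},
\]
the sum being over the distinct rearrangements. With $\langle\cdot\rangle$ the corresponding Gibbs average, we have $\nabla F=\E\langle\Lambda(v)\rangle$, and so $|\nabla F|^2\le CN$.

\medskip\noindent\textit{Step 1: the low chaos components of $\nabla F$ are bounded.} The law of $G$ is invariant under simultaneous permutations of rows and columns. Hence the Gibbs measure, averaged over $G$, is uniform on the rearrangements. It follows that under $\bE\E\langle\cdot\rangle$ the pair $(e,\tilde r)$ has the same law as the original draws. In particular the $v^i$ are then independent, centered and bounded. If $v,v'$ are two independent vectors with this law, then
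\[
\Lambda(v):\Lambda(v')=\Big|N^{-1/2}\sum_iv^i\otimes v'^i\Big|^2
\]
has moments of all orders bounded uniformly in $N$ and $\tau$.

The tensor $\nabla^{k+1}F$ is $\beta^k$ times the $\E$-average of the Gibbs cumulant of order $k+1$ of $\Lambda(v)$. This cumulant is a linear combination, with coefficients depending only on $k$, of terms $\langle\Lambda(v_{l_0})\otimes\dots\otimes\Lambda(v_{l_k})\rangle$, where $v_1,v_2,\dots$ are replicas. Introduce an independent copy of the whole system, including $G$, and denote it by primes. Then
\[
\big|\bE\E\langle\Lambda(v_{l_0})\otimes\dots\otimes\Lambda(v_{l_k})\rangle\big|^2=\bE\E\Big\langle\prod_{j=0}^k\Lambda(v_{l_j}):\Lambda(v'_{l_j})\Big\rangle ,
\]
which is bounded by H\"older's inequality. Thus $|\bE\nabla^{k+1}F|\le C_{k,\beta}$.

\medskip\noindent\textit{Step 2: a rule.} Fix $\theta\in(0,1)$ and let $G'=\theta G+\sqrt{1-\theta^2}\,\tilde G$, where $\tilde G$ is an independent copy of $G$. Given $G$, consider the rule which draws $\tilde G$ and then samples $\tilde r$ from the Gibbs measure of $G'$. For this rule, $\E\Lambda(v)$ equals $\Gamma(G)=\bE[\nabla F(G')\,|\,G]$. The Hermite expansion gives, for every $k_0$,
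\[
\bE|\Gamma(G)|^2=\sum_{k\ge0}\frac{\theta^{2k}}{k!}\,|\bE\nabla^{k+1}F|^2\le C_{k_0,\beta}+\theta^{2k_0}\,\bE|\nabla F|^2\le C_{k_0,\beta}+C\theta^{2k_0}N .
\]
So $\bE|\Gamma(G)|^2=o(N)$, and the rule is allowed with probability tending to one. Every rule has $|\E H_N(v)|\le CNc_N$. Using $\bE[G\,|\,G']=\theta G'$, we obtain
\[
\bE\Xi'(\tau)\ge\frac1N\bE[G:\Gamma(G)]-o(1)=\frac\theta N\,\bE\E\langle H_N(v)\rangle-o(1).
\]
There are at most $e^{CN}$ rearrangements, so $\langle H_N(v)\rangle\ge\max_{\tilde r}H_N(v)-CN/\beta$. By Proposition \ref{prop:E}(ii) and the law of large numbers, $\frac1N\bE\E\max_{\tilde r}H_N(v)=\bar\Ec(\tau)+o(1)$ uniformly in $\tau$. We conclude by letting $\beta\to\infty$ and $\theta\to1$.
\end{proof}

\begin{Proposition}\label{prop:upper}
We have $\limsup_N\bE\sV_N\le\sV$.
\end{Proposition}

\begin{proof}
Fix a strategy and $\delta\in(0,1)$. Let $\nu$ be the law of its history, and $m_k=\E[s(y,\nu)\,|\,\Fc_k]$. This is a function of $(e_j,r_j)_{j\le k}$.

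We build a policy. Before step $k$, agent $i$ has a past $\tau^i_k=(e^i_j,\tilde r^i_j)_{j<k}$. The planner observes $e_k$, draws independent copies $r^i_k$ of $r_k$, and rearranges them into $\tilde r_k$ by a permutation which preserves $(\tau_k,e_k)$. Agent $i$ plays the action that the strategy prescribes for $(\tau^i_k,e^i_k,\tilde r^i_k)$. We write $m^i_k$ for the corresponding value of $m_k$, and $\mathbf m_k=(m^i_k)_{i\le N}$. At step $0$, the rearrangement maximizes $H_N(\mathbf m_0)$. At step $k\ge1$, it is given by an optimal rule for $\Xi'_k(\tau_k)$, defined with the centered function $\sfv=m_k-m_{k-1}$.

Rearranging does not change empirical laws. By induction, $\emp(\tau_k)$ therefore has the same distribution as for $N$ independent copies of the strategy, whatever $G$ is. Hence, uniformly in $G$, we have $\hat\nu\to\nu$ in probability and
\[
\E\,\bar\Ec_k(\tau_k)\to\Ec(m_k-m_{k-1}\,|\,\Fc_k^-),\qquad k\ge1 .
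\]
Also $\frac1N\bE\E H_N(\mathbf m_0)\to\Ec(m_0\,|\,\Fc_0^-)$, by Proposition \ref{prop:E}(ii).

Let $k\ge1$ and $v=\mathbf m_k-\mathbf m_{k-1}$. Denote by $\E_k$ the expectation given everything before step $k$, and let $w=\E_kv$. We have $0\preceq\Lambda(w)\preceq\E_k\Lambda(v)$, and $\Lambda(w)$ has rank at most $D$. Thus
\[
|w|^2=\sqrt N\,\tr\Lambda(w)\le\sqrt{DN}\,|\E_k\Lambda(v)|\le\sqrt D\,\delta N .
\]
Expand the quadratic form $H_N(\mathbf m_{k-1}+v)$. The conditional expectation of the cross term is at most $2c_N|\mathbf m_{k-1}|\,|w|$ in absolute value. Hence
\[
\frac1N\E_kH_N(\mathbf m_k)\ge\frac1NH_N(\mathbf m_{k-1})+\bar\Ec_k(\tau_k)-\max_\tau\big(\bar\Ec_k(\tau)-\Xi'_k(\tau)\big)-C\sqrt\delta\,c_N .
\]
Finally $m^i_n=s(y^i,\nu)$, and $\max_y|s(y,\hat\nu)-s(y,\nu)|\to0$ in probability. Summing over $k$ and using \eqref{eq:Hlip} and Lemma \ref{lem:B}, we get
\[
\limsup_N\bE\sV_N\le\Psi(\nu)-\Rc_n(s(y,\nu))+C\sqrt\delta .
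\]
It remains to let $\delta\to0$ and to minimize over strategies.
\end{proof}

\subsection{Non Gaussian couplings}\label{sec:univ}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The Gaussian case is given by Propositions \ref{prop:lower} and \ref{prop:upper}. In the backward recursion for $N\sV_N$, replace each minimum over $a_k\in\sA^N$ by $-\beta^{-1}\log\sum_{a_k}e^{-\beta(\cdot)}$, and call the result $F_\beta(G)$. Then
\[
|F_\beta-N\sV_N|\le(n+1)N\beta^{-1}\log|\sA| .
\]
The terminal function $N\Psi(\hat\nu)-H_N(S)$ is affine in each $G_{ij}$, with slope at most $K^2N^{-1/2}$. Consider the property that the derivatives of order $p=1,2,3$ in $G_{ij}$ are bounded by $C_\beta N^{-p/2}$. It is preserved by expectations, and it is preserved by soft minima up to a change of $C_\beta$. So $F_\beta$ has this property.

Replace the entries of $G$ by Gaussian ones, one at a time, and use a Taylor expansion of order three. This changes $\bE F_\beta$ by at most $C_\beta N^{-3/2}\sum_{i,j}(1+\bE|G_{ij}|^3)=o(N)$. We let $N\to\infty$ and then $\beta\to\infty$.
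\end{proof}

\section{Convergence in continuous time}

A \emph{segment} is a measurable map $[0,T/n)\to A$. Given a finite set $\sA$ of segments, we say that a control is \emph{of type $\sA$} if, on each interval $[t_k,t_{k+1})$, each agent follows a segment $a_k\in\sA$ chosen at time $t_k$. We let $a_n\in\sA$ be arbitrary. The \emph{noise blocks} of an agent are $B_0=(U,\xi)$ and $B_k=(W_t-W_{t_{k-1}})_{t\in[t_{k-1},t_k]}$ for $1\le k\le n$. They are independent.

\subsection{Two approximations which are uniform in $N$}

\begin{Lemma}\label{lem:delay}
For each $n$ there is a finite set $\sA$ of segments with the following property. For all $N$, $G$ and $\alpha$, there is a control $\alpha'$ of type $\sA$ such that $J_N(\alpha')\le J_N(\alpha)+Cc_Nn^{-1/2}$, where $C$ does not depend on $n$.
\end{Lemma}

\begin{proof}
The set of probabilities on $A$ is compact, and the normalized occupation measures of segments are dense in it. Choose $\sA$ so that the occupation measures of its elements form a $1/n$-net for the $1$-Wasserstein distance. On $[t_k,t_{k+1})$ with $k\ge1$, let $\alpha'^i$ follow the element of $\sA$ whose occupation measure is closest to that of $\alpha^i$ on $[t_{k-1},t_k)$. On $[0,t_1)$ it follows any element.

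Let $X$ and $X'$ be the two state processes, and set
\[
D^i_t=\int_0^t\big[b(U^i,X^i_s,\mu^N_s,\alpha'^i_s)-b(U^i,X^i_s,\mu^N_s,\alpha^i_s)\big]\d s .
\]
Match the contribution of $\alpha'$ on $[t_k,t_{k+1})$ with that of $\alpha$ on $[t_{k-1},t_k)$, and freeze $(X^i_s,\mu^N_s)$ at time $t_{k-1}$ in both. By \eqref{eq:mom}, freezing costs $Cn^{-3/2}$ in $L^2$ for each $k$. The frozen terms differ by at most $Cn^{-2}$. The unmatched intervals have total length at most $4T/n$. Thus $\|D^i_t\|_2\le Cn^{-1/2}$.

Since $\sigma$ is not controlled and $\Wc_2^2(\mu^N_t,\mu'^N_t)\le\frac1N\sum_i|X^i_t-X'^i_t|^2$, Gronwall's lemma gives
\[
\sup_t\frac1N\sum_i\E|X^i_t-X'^i_t|^2\le C/n .
\]
The same matching applied to $f$ then gives $|C_N(\alpha')-C_N(\alpha)|\le Cn^{-1/2}$. The interaction term is handled by \eqref{eq:Hlip}.
\end{proof}

\begin{Lemma}\label{lem:euler}
Fix $n$, a finite set $\sA$ of segments, $\eps\in(0,1)$, and finitely valued functions $e'_k$ of the blocks $B_k$. There are finitely valued functions $e_k$ of $B_k$, refining the $e'_k$, and a finite model with noises $e_k$ and action set $\sA$, such that the following holds.
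\begin{itemize}
\item[(i)] For all $N$ and $G$, the infimum of $J_N$ over controls of type $\sA$ is within $Cc_N\eps$ of $\sV_N$.
\item[(ii)] Take a strategy of the finite model and realize each $r_k$ as a function of $R_k$. Then the resulting control $\alpha\in\Ac_n$ has a cost $J^{(n)}(\alpha)$ within $C\eps$ of the cost of the strategy.
\end{itemize}
The constant $C$ does not depend on $n$, $\sA$, $\eps$ or the $e'_k$.
\end{Lemma}

\begin{proof}
We regard the label as a coordinate of the state with zero drift and volatility. Refine the grid $(t_k)$ into a grid $(s_l)$ of mesh $h$, and consider the scheme
\[
\hat X^i_{s_{l+1}}=\hat X^i_{s_l}+\int_{s_l}^{s_{l+1}}b(\hat X^i_{s_l},\hat\mu_l,\alpha^i_t)\,\d t+\sigma(\hat X^i_{s_l},\hat\mu_l)\,\widehat{\Delta W}{}^i_l,\qquad \hat\mu_l=\emp(\hat X_{s_l}).
\]
Here $\hat X^i_0$ and $\widehat{\Delta W}{}^i_l$ are the conditional expectations of $(U^i,\xi^i)$ and of $W^i_{s_{l+1}}-W^i_{s_l}$ given finite partitions of their ranges. We extend $\hat X$ as a step function. The usual estimate for the Euler scheme, averaged over $i$, bounds $\sup_t\frac1N\sum_i\E|X^i_t-\hat X^i_t|^2$ by a constant times the sum of $h$, the initial error, and $\sum_l\|\Delta W_l-\widehat{\Delta W}_l\|_2^2$. This bound is uniform in $N$ and in the control. We make it smaller than $\eps^2$ by choosing $h$ and then the partitions. The same estimate holds for the single agent equation, with $\hat\mu_l=\Lc(\hat X_{s_l})$.

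Let $e_k$ collect $e'_k$ and the quantized variables of the block $B_k$. For a control of type $\sA$, induction on $l$ shows that $\hat X^i=\mathrm x(y^i,\hat\nu)$, where $\mathrm x$ is a function on $\Yc\times\Pc(\Yc)$, continuous in the measure. The single agent scheme is $\mathrm x(y,\nu)$ with the same function. Let $\Psi(\nu)$ be the integral against $\nu$ of the running and terminal costs along $\mathrm x(\cdot,\nu)$. Let $s(y,\nu)$ be the path of $\phi$ along $\mathrm x(y,\nu)$. It lies in a finite dimensional space of step functions. This defines a finite model, and
\[
|C_N(\alpha)-\E\Psi(\hat\nu)|\le C\eps,\qquad \frac1N\sum_i\E|S^i-s(y^i,\hat\nu)|^2\le C\eps^2 .
\]
Each control of type $\sA$ is a policy, and an optimal policy which uses only the $e_k$ is a control of type $\sA$. Hence (i) follows from \eqref{eq:Hlip}.

For (ii), we have in the same way $|C(\alpha)-\Psi(\nu)|\le C\eps$ and $\|S-s(y,\nu)\|_2\le C\eps$. The variable $s(y,\nu)$ is a function of $(e_k,r_k)_{k\le n}$, and $B_0,R_0,\dots,B_n,R_n$ are independent. So $\Rc_n(s(y,\nu))$ has the same value for the $\sigma$-fields of Section 3 as for those of Section 4. We conclude by \eqref{eq:Rlip}.
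\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent\textit{Step 1: upper bound.} Fix $n$, $\eps\in(0,1)$, and $\alpha\in\Ac_n$ with $J^{(n)}(\alpha)\le V^{(n)}+\eps$. By the stability of the state equation and \eqref{eq:Rlip}, $J^{(n)}$ is continuous on $\Ac_n$ for the norm of $L^2(\d t\otimes\d\mathbb P)$. At the price of another $\eps$, we may therefore assume that the segment followed on $[t_k,t_{k+1})$ is a function of $(e'_j,r_j)_{j\le k}$, where $e'_j$ and $r_j$ are finitely valued functions of $B_j$ and $R_j$. Let $\sA$ be the finite set of segments used, and apply Lemma \ref{lem:euler}. The control $\alpha$ comes from a strategy of the resulting finite model, so $\sV\le V^{(n)}+C\eps$ by (ii). By (i), $V_N\le\sV_N+Cc_N\eps$. Theorem \ref{thm:finite} gives $\limsup_N\bE V_N\le V^{(n)}+C\eps$. Hence
\[
\limsup_N\bE V_N\le V .
\]

\medskip\noindent\textit{Step 2: lower bound.} Fix $n$ and $\eps\in(0,1)$. Take $\sA$ from Lemma \ref{lem:delay}, and apply Lemma \ref{lem:euler} with constant $e'_k$. Then $V_N\ge\sV_N-Cc_N(n^{-1/2}+\eps)$ by (i), and $\sV\ge V^{(n)}-C\eps$ by (ii). By Theorem \ref{thm:finite}, after letting $\eps\to0$,
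\[
\liminf_N\bE V_N\ge V^{(n)}-Cn^{-1/2}\ge V-Cn^{-1/2}.
\]
Since $n$ is arbitrary, the two steps show that $\bE V_N\to V$ and that $V^{(n)}\le V+Cn^{-1/2}$. Convergence in $L^2$ follows from \eqref{eq:var}. \qed

\section{Application: quadratic control costs}

We finally consider the unbounded action set $A=\R^d$, with square integrable controls and
\[
\d X^i_t=\alpha^i_t\,\d t+\d W^i_t,\qquad f(u,x,\mu,a)=\tfrac12|a|^2+f_0(u,x),\qquad g=g(u,x).
\]
We assume that $f_0$, $g$ and $\phi$ are bounded and Lipschitz. For $R\ge1$, let $V_N^R$ and $V^R$ be the $N$-agent value and the limit value \eqref{eq:V} when the actions are restricted to the ball of radius $R$.

\begin{Corollary}
Under Assumption \ref{ass:G}, $V_N$ converges in probability to $\inf_RV^R$.
\end{Corollary}

\begin{proof}
A control which does at least as well as $\alpha=0$ satisfies $\frac1N\sum_i\E\int_0^T|\alpha^i_t|^2\d t\le Cc_N$. Replace $\alpha^i_t$ by $\alpha^i_t\mathbf 1_{\{|\alpha^i_t|\le R\}}$. This lowers the control cost, and it moves the path of agent $i$ by at most $R^{-1}\int_0^T|\alpha^i_t|^2\d t$. Since $\phi$ is bounded and Lipschitz, the new vector $S'$ satisfies $\frac1N\E|S-S'|^2\le Cc_N/R$. By \eqref{eq:Hlip},
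\[
0\le V_N^R-V_N\le Cc_N^{3/2}R^{-1/2}.
\]
The sequence $(c_N)$ is tight, and $V_N^R\to V^R$ by Theorem \ref{thm:main}. The values $V^R$ are nonincreasing in $R$, and bounded below by \eqref{eq:Rlip}. The result follows.
\end{proof}

\begin{Remark}
In this special case, the formula of Bou\'e and Dupuis \cite{BD} gives
\[
V_N=-\frac1N\,\E\log\E\Big[\exp\Big(H_N(S)-\sum_i\Big(\int_0^Tf_0(U^i,X^i_t)\,\d t+g(U^i,X^i_T)\Big)\Big)\,\Big|\,(U^i,\xi^i)_{i\le N}\Big],
\]
where $X^i=\xi^i+W^i$. Thus \eqref{eq:intro} also computes the free energy of a spin glass of Brownian paths at positive temperature, a continuous analogue of the models in \cite{AB,MW}. No such representation is needed for Theorem \ref{thm:main}.
\end{Remark}

\end{document}
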